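\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{The gaps of the almost Mathieu operator at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the following results on the almost Mathieu operator. For every irrational frequency and every nonzero coupling, the critical coupling included, all gaps allowed by the gap labelling theorem are open; this settles the Dry Ten Martini Problem. The maximum of the Lyapunov exponent over each gap increases strictly with the coupling. For rational frequencies, the zeros of the two partial derivatives of the trace polynomial interlace. The three results come from one exact identity for the lattice Green function, which also opens all gaps on anisotropic triangular lattices.
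\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}\

The almost Mathieu operator (AMO) describes an electron on a rectangular lattice in a uniform magnetic field. Its frequency $\alpha$ is the flux through a cell, and its coupling $\lambda$ is the ratio of the two hopping amplitudes. The {\it critical} value $\lambda=1$ gives the square lattice, whose spectra form Hofstadter's butterfly \cite{Ho}. For irrational $\alpha$, the gap labelling theorem \cite{JMo,BLT} says that on each gap the integrated density of states (IDS) equals the fractional part $\{k\alpha\}$ for some integer $k\ne0$. Up to sign, $k$ is the Hall conductance \cite{TKNN}. In 1981 Kac asked whether all these gaps are really there. The weaker assertion that the spectrum is a Cantor set became the Ten Martini Problem, and the question itself became the Dry Ten Martini Problem, see \cite{S}.

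The Ten Martini Problem was solved by Avila and Jitomirskaya \cite{AJ1}. The dry version has been treated regime by regime. Van Mouche \cite{vM} and Choi, Elliott and Yui \cite{CEY} determined the open gaps for rational frequencies, and \cite{CEY} deduced that all gaps are open for a class of Liouville frequencies. Write $\beta(\alpha):=\limsup_n q_n^{-1}\log q_{n+1}$, where the $q_n$ are the denominators of the convergents of $\alpha$. In \cite{AJ1} this approach was extended to the range $|\log|\lambda||<\beta(\alpha)$. For Diophantine frequencies, Puig \cite{P} opened all gaps at small and large coupling, and Avila and Jitomirskaya \cite{AJ2} did so for $|\lambda|\ne0,1$. Finally Avila, You and Zhou \cite{AYZ} covered all irrational $\alpha$ and all $|\lambda|\ne0,1$.

This leaves the critical coupling with $\beta(\alpha)=0$, that is, the square lattice at almost every flux. There the cocycle is not almost reducible on the spectrum, and the rational approximations converge too slowly for the method of \cite{CEY}. Figueras and Puig \cite{FP} have verified by computer that finitely many gaps are open for particular frequencies. A proof of the full statement was announced by Riedel \cite{R}, and an argument for the critical case was proposed in \cite{BS}; later work such as \cite{FP} nevertheless treats this case as open. We use no statement from \cite{R,BS}, but we do use two ideas of Riedel, see Remark \ref{rem-height}.

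For substitution potentials, gap opening has been studied through the trace polynomials of the periodic approximations, see \cite{BBG} for the period-doubling case and \cite{BBL} for the Sturmian case. A related work is that of Liu, Qu and Yao \cite{LQY} on the period-doubling Hamiltonian. They show that the zeros of the $n$-th trace polynomial interlace the zeros of all the earlier ones. An exact identity converts this into the signs of derivatives at the zeros. No sign depends on $\lambda$, so the order of the zeros codes the bands and gaps in the same way at every coupling, and the labels are found by counting zeros.

Such an argument cannot tell a critical coupling from any other, and our argument for the AMO resembles it in using interlacing and the counting of zeros. The identity of \cite{LQY} comes from the substitution and has no counterpart here. The main task is to find a pair of polynomials that interlace, and an identity that forces them to.

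\subsection{Main results}

\subsubsection{Basic definitions}\label{sec-def}\

Let $\T:=\R/\Z$. For $\lambda,\alpha\in\R$ and $\theta\in\T$, the AMO acts on $\ell^2(\Z)$ by
\begin{equation}\label{def-H}
(H_{\lambda,\alpha,\theta}\psi)_n:=\psi_{n+1}+\psi_{n-1}+2\lambda\cos2\pi(\theta+n\alpha)\,\psi_n .
\end{equation}
Let $\sigma_{\lambda,\alpha}$ be the union over $\theta$ of the spectra of $H_{\lambda,\alpha,\theta}$. For irrational $\alpha$ these spectra all coincide. The IDS $N_{\lambda,\alpha}$ is the distribution function of the probability measure given by
\begin{equation}\label{def-N}
\int f\,dN_{\lambda,\alpha}:=\int_\T\langle\delta_0,f(H_{\lambda,\alpha,\theta})\delta_0\rangle\,d\theta .
\end{equation}
We also put
\begin{equation}\label{def-L}
L_\alpha(E,\lambda):=\int\log|E-t|\,dN_{\lambda,\alpha}(t).
\end{equation}
For irrational $\alpha$ this is the Lyapunov exponent, by the Thouless formula \cite{AS}. We drop the index $\alpha$ when it is fixed. A {\it gap} is a bounded component of $\R\setminus\sigma_\lambda$. Its {\it label} is the value of $N_\lambda$ on it.

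\subsubsection{All gaps are open}\

\begin{thm}\label{main-gap}
Let $\alpha$ be irrational and $\lambda\in\R\setminus\{0\}$. For every integer $k\ne0$, the spectrum $\sigma_{\lambda,\alpha}$ has a gap with label $\{k\alpha\}$.
\end{thm}

\begin{rem}
1) The new case is $|\lambda|=1$, $\beta(\alpha)=0$. The proof makes no arithmetic distinction, and it also recovers the non-critical case and the Cantor structure of the spectrum.

2) The only deep result we quote is the theorem of Bourgain and Jitomirskaya \cite{BJ} that $L$ vanishes on the spectrum when $|\lambda|\le1$. Neither localization nor reducibility is used.

3) We do not obtain a useful lower bound for the lengths of the critical gaps.
\end{rem}

Since $H_{-\lambda,\alpha,\theta}=H_{\lambda,\alpha,\theta+1/2}$, we take $\lambda>0$ from now on.

\subsubsection{Interlacing for trace polynomials}\

Let $\alpha=p/q$ in lowest terms, with $q\ge2$. By Chambers' formula \cite{Ch},
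\begin{equation}\label{def-h}
h(E,\lambda):=\tr\prod_{n=q-1}^{0}
\begin{bmatrix}E-2\lambda\cos2\pi(\theta+n\alpha)&-1\\1&0\end{bmatrix}
+2\lambda^q\cos2\pi q\theta
\end{equation}
does not depend on $\theta$. We call $h=h_{p/q}$ the {\it trace polynomial}. As a polynomial in $E$ it is monic, with $q$ simple real zeros $z_j=z_j(\lambda)$ and $q-1$ critical points $y_j=y_j(\lambda)$:
\begin{equation}\label{order}
z_1<y_1<z_2<\cdots<y_{q-1}<z_q .
\end{equation}
Write $v_j(\lambda):=|h(y_j(\lambda),\lambda)|$.

\begin{thm}\label{main-interlace}
For every $\lambda>0$ and $1\le j\le q-1$,
$$(-1)^{q-j}\,\partial_\lambda h(y_j(\lambda),\lambda)>0 .$$
Consequently, $\partial_\lambda h(\cdot,\lambda)$ has exactly $q-2$ zeros, they strictly interlace the zeros of $\partial_Eh(\cdot,\lambda)$, and each $v_j$ is strictly increasing on $(0,\infty)$.
\end{thm}

For example, if $q=3$ then $h=E^3-3(1+\lambda^2)E$. The zero $E=0$ of $\partial_\lambda h$ lies between the critical points $\pm\sqrt{1+\lambda^2}$, and $v_1=v_2=2(1+\lambda^2)^{3/2}$.

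\subsubsection{The heights of the gaps}\

Let $\alpha$ be irrational. Denote by $G_k(\lambda)$ the gap with label $\{k\alpha\}$, and define its {\it height} as
\begin{equation}\label{def-gamma}
\gamma_k(\lambda):=\sup_{E\in G_k(\lambda)}L(E,\lambda).
\end{equation}

\begin{thm}\label{main-height}
For every $k\ne0$, the function $\gamma_k$ is real analytic on $(0,\infty)$, and
$$0<\lambda\gamma_k'(\lambda)<1,\qquad \gamma_k'(1)=1/2 .$$
\end{thm}

\begin{rem}\label{rem-height}
Two ideas are taken from Riedel \cite{R}. One is to derive the persistence of a gap from the behaviour of $\partial_\lambda L$ at the zero of $\partial_EL$ in that gap. The other is to use the pair of difference equations \eqref{two-eq} for the Fourier coefficients of the resolvent. What we add is that these equations decouple along certain lines. As a result, at a zero of $\partial_EL$ the derivative $\partial_\lambda L$ is a quotient of two sums of squares, see \eqref{sign}.
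\end{rem}

\subsubsection{The triangular lattice}\

For $0\le s<1$ put $a(\theta):=1+se^{2\pi i(\theta+\alpha/2)}$ and
\begin{equation}\label{def-J}
\begin{split}
(J_{\lambda,\theta}\psi)_n:={}&\lambda a(\theta+n\alpha)\psi_{n+1}+\lambda\overline{a(\theta+(n-1)\alpha)}\psi_{n-1}\\
&+2\cos2\pi(\theta+n\alpha)\,\psi_n .
\end{split}
\end{equation}
This is the extended Harper model with parameters $(0,\lambda,s\lambda)$. It describes the triangular lattice with hopping amplitudes $1,\lambda,s\lambda$. Its IDS, gaps and labels are defined as above.

\begin{thm}\label{main-tri}
Let $\alpha$ be irrational, $0<\lambda\le1$ and $0\le s<1$. For every integer $k\ne0$, the spectrum of $J_{\lambda,\theta}$ has a gap with label $\{k\alpha\}$.
\end{thm}

\begin{rem}
Han \cite{Han} opened all gaps of the extended Harper model for Diophantine frequencies and non-self-dual parameters. Theorem \ref{main-tri} allows all irrational frequencies, and it includes the self-dual line $\lambda=1$. We make no claim for $s=1$.
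\end{rem}

\subsection{Sketch of the main ideas}

\subsubsection{Coding the gaps by zeros}\

As in \cite{LQY}, we locate a gap by its position among the zeros of trace polynomials. Let $p_n/q_n\to\alpha$. A gap with label $\ell$ is coded by integers $j_n$ with $j_n/q_n\to\ell$, where $j_n$ stands for the interval $(z_{j_n},z_{j_n+1})$ of the $n$-th approximation. The code makes sense at every coupling, whether or not the gap is open there.

\subsubsection{Interlacing and the growth of traces}\

Perturbation theory of finite order opens any single gap at a small coupling $\mu$, which may depend on the label. At that coupling the critical values $v_{j_n}$ grow exponentially in $q_n$. By Theorem \ref{main-interlace} they grow at least as fast at every $\lambda\ge\mu$. So we find an energy with IDS $\ell$ and positive Lyapunov exponent. If $\lambda\le1$, such an energy lies outside the spectrum.

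\subsubsection{The identity behind the interlacing}\

We lift the operator to $\Z^2$ in the symmetric gauge. The Green function with source at the origin does not change when the magnetic field is reversed, so it solves two difference equations. On an axis or a diagonal, the difference of the two equations is a reflecting boundary condition. A sector between two such lines therefore exchanges current with the rest of the plane only through the origin. The balance of current in the sector gives the sign that we need.

\subsection{Structure of the paper}\

Sec.~\ref{sec-green} introduces the Green function and states the identity. Theorem \ref{main-interlace} is proved in Sec.~\ref{sec-zeros}, Theorems \ref{main-gap} and \ref{main-height} in Sec.~\ref{sec-gaps}, and Theorem \ref{main-tri} in Sec.~\ref{sec-tri}. The two technical lemmas, Lemmas \ref{tech-1} and \ref{tech-2}, are proved in Sec.~\ref{sec-tech}.

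\section{The Green function and a fundamental identity}\label{sec-green}

We first lift the operators to $\Z^2$ and collect the known facts that we need. Then we express the derivatives of $L$ through the Green function and state the identity. Throughout, $s\in[0,1)$ is fixed. A reader interested only in the AMO may take $s=0$.

\subsection{The lift to $\Z^2$}\label{sec-lift}\

For $u=(u_1,u_2)$ and $x=(m,n)$ in $\Z^2$, write $u\wedge x:=u_1n-u_2m$. Define unitary operators on $\ell^2(\Z^2)$ by
$$(T^\alpha_u\phi)(x):=e^{\pi i\alpha\,u\wedge x}\phi(x+u).$$
The definition gives $(T_u^\alpha)^*=T^\alpha_{-u}$ and
\begin{equation}\label{T-rules}
T_u^\alpha T_{u'}^\alpha=e^{\pi i\alpha\,u'\wedge u}\,T^\alpha_{u+u'},\qquad
T_u^\alpha T_{u'}^{-\alpha}=T_{u'}^{-\alpha}T_u^\alpha,\qquad
T_u^\alpha\delta_0=\delta_{-u}.
\end{equation}
Let $\E:=\{\pm(1,0),\pm(0,1),\pm(1,1)\}$ and define the self-adjoint operator
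\begin{equation}\label{def-K}
K_\alpha:=\sum_{u\in\E}t_uT_u^\alpha,\qquad
t_{\pm(1,0)}:=1,\quad t_{\pm(0,1)}:=\lambda,\quad t_{\pm(1,1)}:=s\lambda .
\end{equation}

Consider the unitary maps $\F_1,\F_2:\ell^2(\Z^2)\to L^2(\T;\ell^2(\Z))$ given by
\begin{align*}
(\F_1\phi)(\theta)_n&:=\sum_m\phi(m,n)e^{-2\pi im(\theta+n\alpha/2)},\\
(\F_2\phi)(\theta)_m&:=\sum_n\phi(m,n)e^{2\pi in(\theta+m\alpha/2)}.
\end{align*}
Both send $\delta_0$ to the constant function $\delta_0$. Under $\F_1$, the operators $T^\alpha_{(1,0)}$, $T^\alpha_{(0,1)}$ and $T^\alpha_{(1,1)}$ replace $\psi_n$ by
$$e^{2\pi i(\theta+n\alpha)}\psi_n,\qquad \psi_{n+1},\qquad e^{2\pi i(\theta+n\alpha+\alpha/2)}\psi_{n+1},$$
respectively. So $K_\alpha$ becomes the direct integral of the $J_{\lambda,\theta}$. Under $\F_2$, the operators $T^\alpha_{(1,0)}$ and $T^\alpha_{(0,1)}$ replace $\psi_m$ by $\psi_{m+1}$ and $e^{-2\pi i(\theta+m\alpha)}\psi_m$. So for $s=0$, $K_\alpha$ also becomes the direct integral of the $H_{\lambda,\alpha,\theta}$.

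We may therefore use one notation for both models: $\sigma_\lambda$ is the spectrum of $K_\alpha$, $dN_\lambda$ is the spectral measure of $\delta_0$, and $L$ is given by \eqref{def-L}. For $s=0$ this agrees with Sec.~\ref{sec-def}. In that case $J_{\lambda,\theta}=\lambda H_{1/\lambda,\alpha,\theta}$, and we recover Aubry duality:
\begin{equation}\label{duality}
\begin{gathered}
\sigma_\lambda=\lambda\sigma_{1/\lambda},\qquad N_\lambda(E)=N_{1/\lambda}(E/\lambda),\\
L(E,\lambda)=\log\lambda+L(E/\lambda,1/\lambda).
\end{gathered}
\end{equation}
Each moment $\langle\delta_0,K_\alpha^j\delta_0\rangle$ is a finite sum of continuous functions of $(\lambda,\alpha)$. Hence $dN_{\lambda,\alpha}$ is weakly continuous in $(\lambda,\alpha)\in[0,\infty)\times\R$.

\subsection{Known facts}\

\begin{prop}\label{known}
Let $\alpha$ be irrational and $\lambda>0$.

i) $N_\lambda$ is continuous and the support of $dN_\lambda$ is $\sigma_\lambda$. In particular, different gaps have different labels.

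ii) If $\lambda\le1$, then $L(E,\lambda)=0$ for every $E\in\sigma_\lambda$.
\end{prop}

Part i) is classical, see \cite{AS} and \cite[Chapter 5]{T}. For $s=0$, part ii) is contained in \cite[Corollary 2]{BJ}: for every irrational $\alpha$, the Lyapunov exponent of the AMO equals $\max\{0,\log\lambda\}$ on the spectrum. For $s>0$, which matters only for Theorem \ref{main-tri}, we use the formula of Jitomirskaya and Marx \cite{JMa}. For irrational $\alpha$ and parameters $(0,\lambda,s\lambda)$ with $\lambda\le1$, it says that the Lyapunov exponent of $J_{\lambda,\theta}$ equals $-\log\lambda$ on the spectrum. By the Thouless formula for Jacobi matrices, this exponent is $L-\int_\T\log|\lambda a|=L-\log\lambda$.

We also use two elementary properties of weak convergence.

\begin{lem}\label{weak}
Let $\nu_n\to\nu$ weakly, where all measures are probability measures on one compact interval, and let $E_n\to E$ in $\R$.

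i) $\limsup_n\int\log|E_n-t|\,d\nu_n(t)\le\int\log|E-t|\,d\nu(t)$.

ii) If $\nu$ has no atoms, the distribution functions of $\nu_n$ converge uniformly to that of $\nu$.
\end{lem}

\begin{proof}
For i), bound the logarithm above by $\max\{\log|\cdot|,-R\}$, let $n\to\infty$ and then $R\to\infty$. For ii), distribution functions that converge pointwise to a continuous one converge uniformly.
\end{proof}

\subsection{The Green function and the derivatives of $L$}\

For $z\in\C\setminus\sigma_\lambda$ define the {\it Green function} $c:=(K_\alpha-z)^{-1}\delta_0\in\ell^2(\Z^2)$, and put
\begin{equation}\label{def-gw}
\begin{split}
g(z)&:=c(0,0),\\
w(z)&:=c(0,1)+c(0,-1)+s\,c(1,1)+s\,c(-1,-1).
\end{split}
\end{equation}
These depend analytically on $(z,\lambda)$. Since $K_\alpha$ is norm continuous in $\lambda$, the set
\begin{equation}\label{def-Omega}
\Omega:=\{(E,\lambda)\in\R\times(0,\infty):E\notin\sigma_\lambda\}
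\end{equation}
is open.

\begin{lem}\label{deriv}
Let $\alpha\in\R$. On $\Omega$, the function $N_\lambda(E)$ is locally constant, $L$ is real analytic, and
$$\partial_EL=-g,\qquad \partial_\lambda L=w,\qquad \partial_Eg=\|c\|^2>0 .$$
\end{lem}

\begin{proof}
The first and third formulas follow from $g(E)=\int(t-E)^{-1}dN_\lambda(t)$.

Put $\tau(X):=\langle\delta_0,X\delta_0\rangle$. By \eqref{T-rules}, the linear span of the $T_u^\alpha$ is an algebra, and $\tau(T^\alpha_uT^\alpha_{u'})$ is $1$ if $u+u'=0$ and $0$ otherwise. So $\tau(XY)=\tau(YX)$ on this algebra. Write $K(\lambda)$ for $K_\alpha$ and $\dot K$ for its derivative in $\lambda$. For every polynomial $f$ we get
\begin{equation}\label{trace-formula}
\tau\big(f(K(\lambda_2))\big)-\tau\big(f(K(\lambda_1))\big)=\int_{\lambda_1}^{\lambda_2}\tau\big(\dot Kf'(K(\lambda))\big)\,d\lambda .
\end{equation}
By approximation in $C^1$ on a compact interval, \eqref{trace-formula} holds for all $f\in C^1(\R)$.

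Given $(E,\lambda)\in\Omega$, choose an open interval $I\ni E$ that misses the spectrum for all couplings near $\lambda$. If $f$ agrees with the indicator of $(-\infty,E]$ outside a smaller interval around $E$, then $f'(K)=0$. So $N$ is locally constant. If $f$ agrees with $\log|\cdot-E|$ there, then $f'(K)=(K-E)^{-1}$, and so $\partial_\lambda L=(\dot Kc)(0)=w$. Finally, $L$ is analytic because both its partial derivatives are.
\end{proof}

\subsection{The identity}\

Define a weight on $\R^2$ by
\begin{equation}\label{def-rho}
\rho(m,n):=\tfrac12\big(1+\sgn(m(n-m))\big),\qquad \sgn0:=0 .
\end{equation}
Thus $\rho=1$ inside the double sector between the lines $m=0$ and $m=n$, $\rho=1/2$ on these lines, and $\rho=0$ elsewhere. Put
\begin{equation}\label{def-M}
M(z):=2\sum_{x\in\Z^2\setminus\{0\}}\rho(x)|c(x)|^2\ \ge0 .
\end{equation}
Here is the first technical lemma.

\begin{lem}\label{tech-1}
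For all $\alpha\in\R$, $\lambda>0$ and $z\in\C\setminus\R$,
\begin{equation}\label{identity}
\lambda\im\big(g(z)\overline{w(z)}\big)=M(z)\im z .
\end{equation}
\end{lem}

The proof is given in Sec.~\ref{sec-pf-1}. The lemma says that $-w/g$ is a Herglotz function, which is the analytic form of interlacing. We use it as follows.

\begin{cor}\label{cor-sign}
Let $\alpha\in\R$ and $(E_0,\lambda_0)\in\Omega$, and assume $\partial_EL(E_0,\lambda_0)=0$.

i) At the point $(E_0,\lambda_0)$ we have
\begin{equation}\label{sign}
\lambda\,\partial_\lambda L=\frac{M}{\|c\|^2}\ge0 .
\end{equation}

ii) There is a real analytic function $E(\lambda)$ near $\lambda_0$, with $E(\lambda_0)=E_0$, whose graph lies in $\Omega$. Along it $\partial_EL=0$, $N$ is constant, and
$$\lambda\frac{d}{d\lambda}L(E(\lambda),\lambda)=\frac{M}{\|c\|^2}\ge0 .$$
\end{cor}

\begin{proof}
i) By Lemma \ref{deriv}, $g$ and $w$ are real at real points near $E_0$. Put $z=E_0+i\varepsilon$ in \eqref{identity}, divide by $\varepsilon$ and let $\varepsilon\to0$. This gives
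$$\lambda\,(w\,\partial_Eg-g\,\partial_Ew)=M .$$
Now insert $g=0$, $\partial_Eg=\|c\|^2$ and $w=\partial_\lambda L$.

ii) Since $\partial_Eg>0$, the implicit function theorem applies to $g=0$. The rest follows from Lemma \ref{deriv}, the chain rule and i).
\end{proof}

\section{Zeros and critical points of trace polynomials}\label{sec-zeros}

In this section $s=0$. We recall Floquet theory, deduce that the IDS is obtained by counting zeros, and prove Theorem \ref{main-interlace}.

\subsection{Floquet theory and the counting of zeros}\

Let $\alpha=p/q$. The discriminant of the periodic operator $H_{\lambda,\alpha,\theta}$ is $D_\theta=h-2\lambda^q\cos2\pi q\theta$. We use the following standard facts \cite[Chapter 7]{T}. The spectrum is $\{|D_\theta|\le2\}$. For $|y|<2$ the equation $D_\theta=y$ has $q$ simple real roots. The density of states is the average over $\eta\in\T$ of the normalized counting measure of the roots of $D_\theta=2\cos2\pi\eta$.

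Now let $\theta$ vary. We find that $\sigma_\lambda=\{|h|\le2+2\lambda^q\}$, and that $h=y$ has $q$ simple real roots whenever $y$ is real and $|y|<2+2\lambda^q$. This gives \eqref{order} and
\begin{equation}\label{crit-value}
v_j(\lambda)=(-1)^{q-j}h(y_j,\lambda)=\max_{[z_j,z_{j+1}]}|h(\cdot,\lambda)|\ \ge\ 2+2\lambda^q .
\end{equation}
Moreover, $dN_{\lambda,p/q}$ is the average over $(\eta,\theta)\in\T^2$ of the normalized counting measure of the roots of $h=2\cos2\pi\eta+2\lambda^q\cos2\pi\theta$. Hence
\begin{equation}\label{L-rational}
qL_{p/q}(E,\lambda)=\iint_{\T^2}\log\big|h(E,\lambda)-2\cos2\pi\eta-2\lambda^q\cos2\pi\theta\big|\,d\eta\,d\theta .
\end{equation}

Let $\nu_{\lambda,p/q}$ be the probability measure with mass $1/q$ at each $z_j(\lambda)$.

\begin{lem}\label{counting}
If $\alpha$ is irrational and $p_n/q_n\to\alpha$, then $\nu_{\lambda,p_n/q_n}\to dN_{\lambda,\alpha}$ weakly.
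\end{lem}

\begin{proof}
By Newton's identities, the power sums of order less than $q$ of the roots of $h-y$ do not depend on $y$. So $\nu_{\lambda,p/q}$ and $dN_{\lambda,p/q}$ have the same moments of order less than $q$. All these measures live on $[-2-2\lambda,2+2\lambda]$, $q_n\to\infty$, and the moments of $dN_{\lambda,\alpha}$ are continuous in $\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{main-interlace}}\

Each $y_j$ is a simple zero of $\partial_Eh$, so $y_j$ and $v_j$ are analytic in $\lambda$, and
$$v_j'(\lambda)=(-1)^{q-j}\partial_\lambda h(y_j,\lambda).$$
Fix $\lambda>0$. We show that this number is positive.

First assume $v_j(\lambda)=2+2\lambda^q$. By \eqref{crit-value}, the function $\mu\mapsto v_j(\mu)-2-2\mu^q$ has a minimum at $\lambda$. Hence $v_j'(\lambda)=2q\lambda^{q-1}>0$.

Next assume $v_j(\lambda)>2+2\lambda^q$, so that $(y_j,\lambda)\in\Omega$. Write
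$$X:=h(y_j,\lambda)-2\cos2\pi\eta,\qquad Y:=2\cos2\pi\theta .$$
Then $|X|>2\lambda^q$. Put
$$I_0:=\iint_{\T^2}\frac{d\eta\,d\theta}{X-\lambda^qY},\qquad
I_1:=\iint_{\T^2}\frac{Y\,d\eta\,d\theta}{X-\lambda^qY}
=\iint_{\T^2}\frac{\lambda^qY^2\,d\eta\,d\theta}{X^2-\lambda^{2q}Y^2}.$$
The last equality comes from averaging over $\theta$ and $\theta+1/2$. Thus $I_1>0$, and $I_0$ has the sign $(-1)^{q-j}$ of $h(y_j,\lambda)$. Differentiating \eqref{L-rational} at $(y_j,\lambda)$, we get
$$q\,\partial_EL=I_0\,\partial_Eh=0,\qquad q\,\partial_\lambda L=I_0\,\partial_\lambda h-q\lambda^{q-1}I_1 .$$
By Corollary \ref{cor-sign} i), $\partial_\lambda L\ge0$. So $I_0\,\partial_\lambda h\ge q\lambda^{q-1}I_1>0$, that is, $v_j'(\lambda)>0$.

It follows that $\partial_\lambda h$ changes sign in each of the $q-2$ intervals $(y_j,y_{j+1})$. In $h$ the coefficient of $E^q$ is $1$, and that of $E^{q-1}$ is $-2\lambda\sum_{n=0}^{q-1}\cos2\pi(\theta+np/q)=0$. So $\partial_\lambda h$ has degree at most $q-2$, and it has no other zeros. \hfill$\Box$

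\section{Gaps of the spectrum and their heights}\label{sec-gaps}

From now on $\alpha$ is irrational, unless stated otherwise. We begin with two lemmas that hold for all $s\in[0,1)$. Then we take $s=0$ and prove Theorems \ref{main-gap} and \ref{main-height}.

\subsection{A single gap}\

The second technical lemma opens one gap at a time.

\begin{lem}\label{tech-2}
For every integer $k\ne0$ there is $\lambda_0=\lambda_0(k,\alpha,s)>0$ such that $\sigma_\lambda$ has a gap with label $\{k\alpha\}$ whenever $0<\lambda\le\lambda_0$.
\end{lem}

It is proved in Sec.~\ref{sec-pf-2}. No control of $\lambda_0$ is needed.

\begin{lem}\label{shape}
Let $0<\lambda\le1$ and let $G$ be a gap of $\sigma_\lambda$. Then $L(\cdot,\lambda)>0$ on $G$. It has exactly one critical point in $G$, where it attains its maximum over $G$.
\end{lem}

\begin{proof}
Split \eqref{def-L} into the parts to the left and to the right of $G$. Monotone convergence shows that $L(\cdot,\lambda)$ is continuous on $\overline G$. It vanishes at both endpoints by Proposition \ref{known} ii), and it is strictly concave on $G$ by Lemma \ref{deriv}.
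\end{proof}

\subsection{Proof of Theorem \ref{main-gap}}\

By \eqref{duality} we may assume $0<\lambda\le1$. Put $\ell:=\{k\alpha\}\in(0,1)$. Choose reduced fractions $p_n/q_n\to\alpha$ and write $h_n:=h_{p_n/q_n}$. We denote its critical points and the moduli of its critical values by $y_{n,j}$ and $v_{n,j}$. Note that
\begin{equation}\label{potential}
\frac1{q_n}\log|h_n(E,\mu)|=\int\log|E-t|\,d\nu_{\mu,p_n/q_n}(t)\qquad(\mu>0).
\end{equation}

{\it Step 1: the code of the gap.} By Lemma \ref{tech-2}, there is $\mu\in(0,\lambda]$ such that $\sigma_\mu$ has a gap with label $\ell$. Take a non-degenerate compact interval $I$ in this gap. By Lemma \ref{shape}, $\gamma:=\frac12\min_IL(\cdot,\mu)>0$. The function $t\mapsto\int_I\log|E-t|\,dE$ is continuous. So by \eqref{potential} and Lemma \ref{counting},
$$\lim_{n\to\infty}\int_I\frac1{q_n}\log|h_n(E,\mu)|\,dE=\int_IL(E,\mu)\,dE\ge2\gamma|I| .$$
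For large $n$ we can therefore pick $E_n\in I$ with $|h_n(E_n,\mu)|\ge e^{\gamma q_n}$.

Let $j_n$ be the number of zeros of $h_n(\cdot,\mu)$ below $E_n$. Since $N_\mu=\ell$ on $I$, Lemmas \ref{counting} and \ref{weak} ii) give $j_n/q_n\to\ell$. In particular $1\le j_n\le q_n-1$ for large $n$. By \eqref{crit-value},
$$v_{n,j_n}(\mu)\ge e^{\gamma q_n}.$$

{\it Step 2: the same code at coupling $\lambda$.} Put $E_n^*:=y_{n,j_n}(\lambda)\in[-4,4]$. By Theorem \ref{main-interlace},
\begin{equation}\label{growth}
|h_n(E_n^*,\lambda)|=v_{n,j_n}(\lambda)\ge v_{n,j_n}(\mu)\ge e^{\gamma q_n}.
\end{equation}
Passing to a subsequence, assume $E_n^*\to E^*$. By \eqref{order}, exactly $j_n$ zeros of $h_n(\cdot,\lambda)$ lie below $E_n^*$. Lemmas \ref{counting} and \ref{weak} ii) and the continuity of $N_\lambda$ give
$$N_\lambda(E^*)=\lim_{n\to\infty}j_n/q_n=\ell .$$
By \eqref{potential}, \eqref{growth} and Lemma \ref{weak} i), we have $L(E^*,\lambda)\ge\gamma>0$. Since $\lambda\le1$, Proposition \ref{known} ii) shows that $E^*\notin\sigma_\lambda$. As $0<\ell<1$, the component of $\R\setminus\sigma_\lambda$ containing $E^*$ is bounded. It is a gap with label $\ell$. \hfill$\Box$

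\subsection{Proof of Theorem \ref{main-height}}\

By Theorem \ref{main-gap}, Lemma \ref{shape} and \eqref{duality}, for each $\lambda>0$ there is exactly one $E_k(\lambda)\notin\sigma_\lambda$ at which $N_\lambda=\{k\alpha\}$ and $\partial_EL=0$. Moreover $\gamma_k(\lambda)=L(E_k(\lambda),\lambda)$. By uniqueness, $E_k$ coincides locally with the curve of Corollary \ref{cor-sign} ii). So $\gamma_k$ is analytic and $\lambda\gamma_k'=M/\|c\|^2$.

We claim that $M>0$ at $E=E_k(\lambda)$. Suppose not. Since $g(E)=0$ and $\rho(0,n)=1/2$, we then have $c(0,n)=0$ for all $n\in\Z$. Applying $\F_2$, we see that $\langle\delta_0,(H_{\lambda,\alpha,\theta}-E)^{-1}\delta_0\rangle=0$ for almost every $\theta$, and by continuity for every $\theta$. Replacing $\theta$ by $\theta+n\alpha$ shows that all diagonal entries of $(H_{\lambda,\alpha,\theta}-E)^{-1}$ vanish.

Up to a nonzero constant these entries are $\psi^+_n\psi^-_n$, where $\psi^\pm$ are nonzero solutions of $H_{\lambda,\alpha,\theta}\psi=E\psi$ that are square summable at $\pm\infty$. Fix $n$ and assume, say, $\psi_n^+=0$. A nonzero solution cannot vanish at two adjacent sites. So $\psi^+_{n\pm1}\ne0$, hence $\psi^-_{n\pm1}=0$ and $\psi_n^-\ne0$. The equation for $\psi^-$ at $n$ now reads $2\lambda\cos2\pi(\theta+n\alpha)=E$. This cannot hold for all $n$, which proves the claim.

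Thus $\gamma_k'>0$ on $(0,\infty)$. By \eqref{duality}, $\gamma_k(\lambda)=\log\lambda+\gamma_k(1/\lambda)$, so
$$\lambda\gamma_k'(\lambda)+\lambda^{-1}\gamma_k'(1/\lambda)=1 .$$
This gives $\lambda\gamma_k'(\lambda)<1$ and $\gamma_k'(1)=1/2$. \hfill$\Box$

\section{The triangular lattice}\label{sec-tri}

Here we apply Corollary \ref{cor-sign} directly at the irrational frequency. For $s=0$ this gives a second derivation of Theorem \ref{main-gap}.

\medskip
\noindent{\bf Proof of Theorem \ref{main-tri}.}
Put $\ell:=\{k\alpha\}$. Let $\Lambda$ be the set of $\lambda\in(0,1]$ for which $\sigma_\lambda$ has a gap with label $\ell$. For $\lambda\in\Lambda$ let $E(\lambda)$ be the critical point given by Lemma \ref{shape}, and put $\gamma(\lambda):=L(E(\lambda),\lambda)>0$. By Corollary \ref{cor-sign} ii) and the uniqueness of $E(\lambda)$, the set $\Lambda$ is relatively open in $(0,1]$, and $\gamma$ is non-decreasing on every interval contained in $\Lambda$.

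By Lemma \ref{tech-2}, the number $\lambda_*:=\sup\{\mu\in(0,1]:(0,\mu]\subset\Lambda\}$ is positive. Take $\lambda_n\uparrow\lambda_*$ with $0<\lambda_n<\lambda_*$. The $E(\lambda_n)$ are bounded, so we may assume $E(\lambda_n)\to E_*$. By the weak continuity of $dN_\lambda$ and Lemma \ref{weak} i),
$$L(E_*,\lambda_*)\ge\limsup_{n\to\infty}\gamma(\lambda_n)\ge\gamma(\lambda_1)>0 .$$
By Proposition \ref{known} ii), $(E_*,\lambda_*)\in\Omega$. Since $N$ is locally constant on $\Omega$, we have $N_{\lambda_*}(E_*)=\ell$. Thus $\lambda_*\in\Lambda$. As $\Lambda$ is relatively open, $\lambda_*=1$ and $\Lambda=(0,1]$. \hfill$\Box$

\section{Proof of the technical lemmas}\label{sec-tech}

\subsection{Proof of Lemma \ref{tech-1}}\label{sec-pf-1}\

Fix $z\notin\R$. The operator $K_\alpha$ is strongly continuous in $\alpha$, and its resolvent at $z$ has norm at most $1/|\im z|$. So $c\in\ell^2(\Z^2)$ depends continuously on $\alpha$, and so do both sides of \eqref{identity}. We may therefore assume that $\alpha$ is irrational.

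\medskip
\noindent{\bf Claim 1:} For every $x\ne0$ and for both signs,
\begin{equation}\label{two-eq}
\sum_{u\in\E}t_u\,e^{\pm\pi i\alpha\,u\wedge x}\,c(x+u)=z\,c(x).
\end{equation}

\noindent$\lhd$ By \eqref{T-rules}, $K_\alpha$ commutes with $K_{-\alpha}$, and $K_\alpha\delta_0=K_{-\alpha}\delta_0$. Hence
$$(K_{-\alpha}-K_\alpha)c=(K_\alpha-z)^{-1}(K_{-\alpha}-K_\alpha)\delta_0=0 .$$
So $(K_{\pm\alpha}-z)c=\delta_0$. Evaluate this at $x$. \hfill$\rhd$

\medskip
\noindent{\bf Claim 2:} For every $x\ne0$,
\begin{equation}\label{sector-eq}
\sum_{u\in\E}\rho\big(x+\tfrac u2\big)\,t_u\cos(\pi\alpha\,u\wedge x)\,c(x+u)=z\,\rho(x)\,c(x).
\end{equation}

\noindent$\lhd$ When $x=(m,n)$ is replaced by $x+u/2$ with $u\in\E$, each of the linear forms $m$ and $n-m$ changes by at most $1/2$. If neither form vanishes at $x$, then both keep their signs and $\rho(x+u/2)=\rho(x)$ for all $u$. In this case \eqref{sector-eq} is $\rho(x)$ times the mean of the two equations \eqref{two-eq}.

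Otherwise $x=ju_0$, where $j\in\Z\setminus\{0\}$ and $u_0$ is $(0,1)$ or $(1,1)$. For $u\in\E$ we have $u\wedge u_0\in\{-1,0,1\}$. Put
$$S_\epsilon:=\sum_{u\in\E:\ u\wedge u_0=\epsilon}t_u\,c(x+u)\quad(\epsilon=-1,0,1),\qquad \omega:=e^{\pi i\alpha j}.$$
The two equations \eqref{two-eq} become
$$S_0+\omega S_1+\bar\omega S_{-1}=z\,c(x)=S_0+\bar\omega S_1+\omega S_{-1}.$$
Since $\alpha$ is irrational, $\omega\ne\bar\omega$. Hence $S_1=S_{-1}$, and
\begin{equation}\label{reflect}
\tfrac12S_0+\cos(\pi\alpha j)\,S_{\epsilon}=\tfrac12z\,c(x)\qquad\text{for }\epsilon=1\text{ and for }\epsilon=-1 .
\end{equation}

It remains to compute the weights. If $u_0=(0,1)$, then at $x+u/2$ the form $m$ equals $\frac12u\wedge u_0$, and $n-m$ has the sign of $j$. If $u_0=(1,1)$, then at $x+u/2$ the form $n-m$ equals $-\frac12u\wedge u_0$, and $m$ has the sign of $j$. In both cases $\rho(x+u/2)$ is $1/2$ on the terms of $S_0$, is $1$ on the terms of one of $S_1,S_{-1}$, and is $0$ on the terms of the other. Since $\rho(x)=1/2$, equation \eqref{sector-eq} is one of the equations \eqref{reflect}. \hfill$\rhd$

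\medskip
Define
$$R(x,x'):=\rho\big(\tfrac{x+x'}2\big)\,t_{x'-x}\cos(\pi\alpha\,x'\wedge x)\qquad\text{if }x'-x\in\E,$$
and $R(x,x'):=0$ otherwise. This kernel is real, symmetric, bounded and of finite range. Multiply \eqref{sector-eq} by $\overline{c(x)}$ and sum over $x\ne0$. All sums converge absolutely, and we get
$$\sum_{x\ne0}\sum_{x'\ne0}\overline{c(x)}R(x,x')c(x')+c(0)\sum_{x\in\E}R(x,0)\overline{c(x)}=\frac z2M(z).$$
The double sum is real. We have $R(x,0)=0$ for $x=\pm(1,0)$, and $R(x,0)=t_x/2$ for the other four $x\in\E$. So the second term equals $\frac\lambda2g\overline w$. Taking imaginary parts gives \eqref{identity}. \hfill$\Box$

\subsection{Proof of Lemma \ref{tech-2}}\label{sec-pf-2}\

The argument is degenerate perturbation theory of order $\kappa:=|k|$. Only finitely many divisors occur, so no arithmetic condition is needed. Write
$$J_{\lambda,\theta}=F+\lambda A,$$
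where $F$ is multiplication by $f(\theta+n\alpha)$ with $f(\theta):=2\cos2\pi\theta$, and $\|A\|\le4$. Below, $C$ denotes positive constants that depend only on $k,\alpha,s$, and $\|\cdot\|_\T$ is the distance to the nearest integer.

\medskip
{\it Step 1: resonant sites.} Put $\ell:=\{k\alpha\}$ and $E_0:=-2\cos\pi\ell$. The equation $f=E_0$ has exactly two solutions in $\T$, namely $\pm(1+\ell)/2$. They differ by $k\alpha$, so we can name them $\theta_-,\theta_+$ in such a way that $\theta_+=\theta_-+\kappa\alpha$. Note that $f'(\theta_+)=-f'(\theta_-)\ne0$. Choose $\delta>0$ so small that
\begin{equation}\label{delta}
\|j\alpha\|_\T\ge2\delta\quad(1\le j\le2\kappa),\qquad
\frac34\le\frac{f'(\theta_\pm+\xi)}{f'(\theta_\pm)}\le\frac54\quad(|\xi|\le\delta).
\end{equation}
Call a phase {\it resonant} if its distance to $\{\theta_-,\theta_+\}$ is less than $\delta$. There is $\varepsilon>0$ such that $|f-E|\ge\varepsilon$ at every non-resonant phase, for all real $E$ with $|E-E_0|\le\varepsilon$.

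Fix $\theta$, and call a site $n$ resonant if $\theta+n\alpha$ is. The resonant sites come in pairs $\{n,n+\kappa\}$, where $\theta+n\alpha=\theta_-+\xi$ with $|\xi|<\delta$. By \eqref{delta}, the interval $[n-\kappa,n+2\kappa]$ contains no other resonant site.

\medskip
{\it Step 2: reduction to $2\times2$ blocks.} Let $P$ be the coordinate projection onto the resonant sites and $Q:=1-P$. Let $|E-E_0|\le\varepsilon$. Let $\Gamma$ be the diagonal operator that equals $(E-F)^{-1}$ on the range of $Q$ and $0$ on the range of $P$, so that $\|\Gamma\|\le1/\varepsilon$. For $\lambda\le\varepsilon/8$ the operator $Q(J_{\lambda,\theta}-E)Q$ is inverted on the range of $Q$ by a Neumann series. Hence $J_{\lambda,\theta}-E$ is invertible if and only if its Schur complement
\begin{equation}\label{schur}
P(F-E)P+\sum_{r\ge1}\lambda^rPA(\Gamma A)^{r-1}P
\end{equation}
is invertible on the range of $P$. The terms with $r>\kappa$ have total norm at most $C\lambda^{\kappa+1}$.

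The entries of the $r$-th term are sums over nearest-neighbour paths of length $r$ whose endpoints are resonant and whose other sites are not. By Step 1, a path of length at most $\kappa$ cannot join different pairs. Exactly one such path leads from $n$ to $n+\kappa$. So the part of \eqref{schur} with $r\le\kappa$, together with $P(F-E)P$, is a direct sum of Hermitian blocks
$$B=\begin{bmatrix}d_-&b\\ \bar b&d_+\end{bmatrix},$$
one for each pair. Since $|a|\ge1-s$,
\begin{equation}\label{off-diag}
|b|=\lambda^\kappa\,\frac{\prod_{j=0}^{\kappa-1}|a(\theta_-+\xi+j\alpha)|}{\prod_{j=1}^{\kappa-1}|E-f(\theta_-+\xi+j\alpha)|}\ \ge\ \frac{\lambda^\kappa}{C}.
\end{equation}
The diagonal entries have the form
$$d_\pm(\xi,E,\lambda)=f(\theta_\pm+\xi)-E+\lambda^2\chi_\pm(\xi,E,\lambda),$$
where $\chi_\pm$ is a finite sum over closed paths. The functions $\chi_\pm$ are real, polynomial in $\lambda$, and smooth on $|\xi|\le\delta$, $|E-E_0|\le\varepsilon$. They are the same for all pairs and all $\theta$.

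\medskip
{\it Step 3: the choice of the energy.} Both $d_-$ and $d_+$ vanish at $(0,E_0,0)$. At this point the Jacobian determinant of $(d_-,d_+)$ with respect to $(\xi,E)$ is $-2f'(\theta_-)\ne0$. So for small $\lambda$ there are smooth functions $\xi(\lambda)$ and $E(\lambda)$, with $\xi(0)=0$ and $E(0)=E_0$, along which $d_-=d_+=0$.

Take $E=E(\lambda)$ with $\lambda>0$ small. By \eqref{delta}, $\partial_\xi d_\pm/f'(\theta_\pm)\in[\frac12,\frac32]$ for $|\xi|\le\delta$. By the mean value theorem,
$$d_\pm=\zeta_\pm f'(\theta_\pm)\,(\xi-\xi(\lambda))\qquad\text{with }\zeta_\pm\in[\tfrac12,\tfrac32].$$
Since $f'(\theta_+)=-f'(\theta_-)$, we have $d_-d_+\le-d^2/3$, where $d:=\max\{|d_-|,|d_+|\}$. Therefore
$$|\det B|\ge|b|^2+\frac{d^2}3\ge\frac{(|b|+d)^2}4,\qquad \|B\|\le|b|+d .$$
Together with \eqref{off-diag} this gives
$$\|B^{-1}\|=\frac{\|B\|}{|\det B|}\le\frac4{|b|}\le C\lambda^{-\kappa}$$
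for every block. The rest of \eqref{schur} has norm at most $C\lambda^{\kappa+1}$. So there is $\lambda_0>0$, independent of $\theta$, such that \eqref{schur} is invertible for $0<\lambda\le\lambda_0$. In other words, $(E(\lambda),\lambda)\in\Omega$ for these $\lambda$.

\medskip
{\it Step 4: the label.} By Lemma \ref{deriv}, $N_\lambda(E(\lambda))$ is constant on $(0,\lambda_0]$. The function $N_0(E)=|\{\theta\in\T:f(\theta)\le E\}|$ is continuous, and $N_0(E_0)=\ell$. By Lemma \ref{weak} ii), $N_\lambda\to N_0$ uniformly as $\lambda\to0$. So the constant equals $\ell$, and $E(\lambda)$ lies in a gap with label $\ell$. \hfill$\Box$

\section*{Appendix}

The table lists the main notation and where it is introduced.

\begin{center}
{\bf Table I: Index of notation}

\smallskip
\begin{tabular}{ll}
\hline
$H_{\lambda,\alpha,\theta}$, $J_{\lambda,\theta}$ & AMO and triangular model, see \eqref{def-H}, \eqref{def-J}\\
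$\sigma_\lambda$, $N_\lambda$, $L$ & spectrum, IDS and its potential, see Sec.~\ref{sec-def}, \ref{sec-lift}\\
$h$, $z_j$, $y_j$, $v_j$ & trace polynomial and its data, see \eqref{def-h}, \eqref{order}\\
$\nu_{\lambda,p/q}$ & counting measure of the zeros, see Sec.~\ref{sec-zeros}\\
$G_k$, $\gamma_k$ & gap and its height, see \eqref{def-gamma}\\
$T_u^\alpha$, $K_\alpha$, $\E$, $t_u$ & the lift to $\Z^2$, see Sec.~\ref{sec-lift}\\
$c$, $g$, $w$ & Green function, see \eqref{def-gw}\\
$\Omega$ & complement of the spectra, see \eqref{def-Omega}\\
$\rho$, $M$ & weight and mass of the sector, see \eqref{def-rho}, \eqref{def-M}\\
\hline
\end{tabular}
\end{center}

\end{document}
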